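\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\def\C{{\bf C}}
\def\ra{\rightarrow}
\def\B{{\mathcal B}}
\DeclareMathOperator{\dist}{dist}

\title{Bounded cocycles on simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a simple unital C*-algebra and let $E$ be a C*-correspondence over $A$, for example $A$ itself. We prove that every bounded Hochschild $2$-cocycle on $A$ with values in $E$ has a bounded primitive, and that the same holds in every degree when $A$ has no tracial state. These are versions in higher degree of the theorems of Gottschalk--Hedlund and of Sakai. The method also shows that every simple unital C*-algebra is stable under small perturbations of its multiplication. Hence a C*-algebra close to $A$ for the Banach--Mazur distance is isomorphic to $A$ or to its opposite.
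\end{abstract}

\maketitle

\section{Introduction.}

Building on work of Gottschalk and Hedlund \cite{gh} and of Coronel, Navas and Ponce \cite{cnp}, J. Renault showed in \cite{ren:bdd} that bounded cocycles over a minimal groupoid are continuous coboundaries. Results of this kind have a counterpart for C*-algebras, where minimality becomes simplicity and cocycles become derivations. The purpose of this paper is to take that counterpart beyond degree one. There are two obstacles. The primitive has to be found in the C*-algebra itself, where weak limits are not available. Moreover, a multilinear map which is merely bounded has no Hilbert space factorization.

We begin with the two results in degree one.

\begin{thm}[Renault \cite{ren:bdd}]\label{Renault}
Suppose that $G$ is a locally compact groupoid which is minimal and whose unit space is compact and metrizable. Then every bounded continuous cocycle on $G$ with values in a second countable continuous $G$-Hilbert bundle is the coboundary of a continuous section.
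\end{thm}

\begin{thm}[Sakai \cite{sak}]\label{Sakai}
Every derivation of a simple unital C*-algebra is inner.
\end{thm}

They are related as follows. Pointwise multiplication by a real cocycle is a derivation of the convolution algebra of $G$, and this derivation is bounded exactly when the cocycle is \cite{ren:approach}. In the same way, a $G$-Hilbert bundle gives a C*-correspondence over $C^*(G)$, and a cocycle with values in the bundle gives a derivation with values in the correspondence \cite{ren:der}. This tells us which coefficients to use.

\begin{defn}
A \emph{correspondence} over a unital C*-algebra $A$ is a right Hilbert $A$-module $E$ with a unital $*$-homomorphism from $A$ to the adjointable operators on $E$. The basic example is $E=A$.
\end{defn}

For a Banach $A$-bimodule $E$, let $C^n(A,E)$ be the space of bounded $n$-linear maps $A^n\ra E$, with $C^0(A,E)=E$. The Hochschild coboundary is
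\begin{align*}
\partial\varphi(x_1,\dots,x_{n+1})={}&x_1\varphi(x_2,\dots,x_{n+1})+\sum_{i=1}^n(-1)^i\varphi(x_1,\dots,x_ix_{i+1},\dots,x_{n+1})\\
&+(-1)^{n+1}\varphi(x_1,\dots,x_n)x_{n+1},
\end{align*}
and $H^n(A,E)$ is the kernel of $\partial$ modulo its image (no closure is taken). If $\varphi=\partial\chi$, we call $\chi$ a primitive of $\varphi$. Theorem \ref{Sakai} says that $H^1(A,A)=0$. Here is our main result.

\begin{thm}\label{main}
Let $A$ be a simple unital C*-algebra and let $E$ be a correspondence over $A$. Then
\begin{enumerate}
\item[(i)] $H^1(A,E)=H^2(A,E)=0$;
\item[(ii)] if $A$ has no tracial state, $H^n(A,E)=0$ for all $n\ge1$.
\end{enumerate}
In each case an $n$-cocycle $\varphi$ has a primitive of norm at most $C_n\|\varphi\|$, where $C_n$ depends only on $n$.
\end{thm}

We do not assume that $A$ is separable or nuclear, nor that the cocycles are completely bounded. Thus $H^2(A,A)=0$ for the CAR algebra, the irrational rotation algebras and the reduced C*-algebras of non-abelian free groups. All the groups $H^n(A,A)$, $n\ge 1$, vanish for the Cuntz algebras and the Calkin algebra. To our knowledge, each of these cases is new.

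The classical use of these groups is in perturbation theory. By a theorem of Johnson \cite{joh:pert} and of Raeburn and Taylor \cite{rt}, a Banach algebra with $H^2(A,A)=H^3(A,A)=0$ is stable under small perturbations of its multiplication. We are not able to compute $H^3(A,A)$ when $A$ has a trace, but our method gives stability without it.

\begin{thm}\label{stability}
There are universal constants $\epsilon_0,C>0$ with the following property. Let $A$ be a simple unital C*-algebra and let $m:A\times A\ra A$ be an associative bilinear map such that $\|m(x,y)-xy\|\le\epsilon\|x\|\|y\|$ for all $x,y$, where $\epsilon\le\epsilon_0$. Then there is a linear bijection $T:A\ra A$ such that $\|T-{\rm id}\|\le C\epsilon$ and $T(m(x,y))=T(x)T(y)$ for all $x,y$.
\end{thm}

\begin{cor}\label{Amir}
There is a universal constant $\epsilon>0$ such that a C*-algebra whose Banach--Mazur distance to a simple unital C*-algebra $A$ is less than $1+\epsilon$ is $*$-isomorphic to $A$ or to $A^{\rm op}$.
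\end{cor}

Most known vanishing theorems in higher degree concern dual modules. For a von Neumann algebra $M$, the study of $H^n(M,M)$ goes back to Kadison and Ringrose \cite{kr}. Christensen and Sinclair proved that its completely bounded version vanishes (see \cite{cs:module,ss}), and the equality $H^n(M,M)=0$ has recently been proved in the preprint \cite{oai:coh}, which we do not use. Christensen and Sinclair also proved that $H^n(A,A^*)=0$ when $A$ has no bounded trace \cite{cs:dual}. For commutative algebras, the analogue of Corollary \ref{Amir} is the theorem of Amir \cite{amir} and Cambern \cite{cam}. Ricard and Roydor \cite{rr} proved an analogue for von Neumann algebras and separable nuclear C*-algebras, under the stronger hypothesis that the completely bounded Banach--Mazur distance is close to $1$.

Part (i) of Theorem \ref{main} and Theorem \ref{stability} use one recent result, namely the derivation estimate which comes with the solution of Kadison's similarity problem in the preprint \cite{oai:sim}. It is stated below as Theorem \ref{similarity}. It is classical when $A$ is nuclear, and part (ii) does not depend on it.

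The proof of Theorem \ref{main} has two steps. Hereditary subalgebras play the role of open subsets of the unit space. We first show that a cocycle of any degree is as close as we like to a coboundary on some hereditary subalgebra. We then use simplicity to spread this information over the whole algebra. This follows the pattern of \cite{cnp} and \cite[Section 3]{ren:bdd}, where one finds a point of continuity and then invokes minimality.

\section{Existence of a local primitive.}

From now on, $A$ is a simple unital C*-algebra, represented irreducibly (hence faithfully) on a Hilbert space $H$, and $E$ is a correspondence over $A$. Scalar products are linear in the second variable. We set
$$H'=E\otimes_AH,\qquad Y=\B(H,H').$$
We identify $f\in E$ with the operator $\xi\mapsto f\otimes\xi$. Then $E$ is a closed sub-bimodule of $Y$ and $f^*f\in A$ for all $f\in E$. When $E=A$, we have $Y=\B(H)$.

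If $A$ is finite dimensional, $(-1)^n\int\varphi(x_1,\dots,x_{n-1},u)u^*du$, where the integral is over the unitary group, is a primitive of the $n$-cocycle $\varphi$. In this section and the next, we therefore assume that $A$ is infinite dimensional.

By a \emph{hereditary subalgebra} we always mean a non-zero hereditary C*-subalgebra $B$ of $A$. In any representation of $A$ on a Hilbert space $L$, we write $P_B$ for the projection onto $\overline{BL}$. We write $G(B)$ for the unitary group of $B+\C1$.

It will be useful to allow cochains whose values are only close to $E$.

\begin{defn}
For $\varphi\in C^n(A,Y)$ and a hereditary subalgebra $B$, we set
$$\|\varphi\|_B=\sup\|b\varphi(x_1,\dots,x_n)b'\|,\qquad
|\varphi|_B=\sup\dist\big(b\varphi(x_1,\dots,x_n)b',E\big),$$
where $b,b',x_1,\dots,x_n$ run over the unit ball of $B$. We write $|\varphi|$ for $|\varphi|_A$.
\end{defn}

Thus $|\varphi|=0$ means that $\varphi$ takes its values in $E$. In the definition of $\|\varphi\|_B$, one may replace $b$ and $b'$ by $P_B$. We also use the notation $\|\varphi\|_B$ for cochains with values in the operators on other representation spaces.

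We first recall the formulas behind the Morita invariance of Hochschild cohomology. Let $v=(v_i)$ be a finite family in $A$ and let $\varphi$ be an $n$-cochain, $n\ge1$. Summing over all the indices $i_0,i_1,\dots$, we set
\begin{align*}
(v\cdot\varphi)(x_1,\dots,x_n)&=\sum v_{i_0}\varphi(v_{i_0}^*x_1v_{i_1},\dots,v_{i_{n-1}}^*x_nv_{i_n})v_{i_n}^*,\\
(h_v\varphi)(x_1,\dots,x_{n-1})&=\sum_{j=0}^{n-1}(-1)^j\sum\varphi(x_1,\dots,x_j,v_{i_j},v_{i_j}^*x_{j+1}v_{i_{j+1}},\\
&\hskip4.5cm\dots,v_{i_{n-2}}^*x_{n-1}v_{i_{n-1}})v_{i_{n-1}}^*.
\end{align*}
These expressions depend on $v$ only through the tensor $\sum v_i\otimes v_i^*$.

\begin{lem}\label{homotopy}
Let $B$ be a hereditary subalgebra on which $\sum v_iv_i^*$ acts as a unit, and let $\varphi$ be an $n$-cocycle with values in a Banach bimodule. Then for $b,b',x_1,\dots,x_n\in B$ and $y\in A$,
\begin{enumerate}
\item[(i)] $b\,(v\cdot\varphi-\varphi-\partial h_v\varphi)(x_1,\dots,x_n)\,b'=0$;
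\item[(ii)] $b\,\big(\partial(v\cdot\varphi)\big)(x_1,\dots,x_n,y)\,b'=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x=x_0\otimes\dots\otimes x_{n+1}$, put $\tilde\varphi(x)=x_0\varphi(x_1,\dots,x_n)x_{n+1}$. Then $\partial$ becomes composition with $d=\sum(-1)^id_i$, where $d_i$ multiplies the factors of rank $i$ and $i+1$. Omitting the indices of the $v$'s, define for $0\le j\le n$
\begin{align*}
F(x)&=\sum x_0v\otimes v^*x_1v\otimes\dots\otimes v^*x_nv\otimes v^*x_{n+1},\\
s_j(x)&=\sum x_0\otimes\dots\otimes x_j\otimes v\otimes v^*x_{j+1}v\otimes\dots\otimes v^*x_nv\otimes v^*x_{n+1}.
\end{align*}
The operations $v\cdot{}$ and $h_v$ become composition with $F$ and with $s=\sum(-1)^js_j$. On tensors whose factors belong to $B$, we have
\begin{gather*}
d_0s_0=F,\qquad d_{n+1}s_n={\rm id},\qquad d_{j+1}s_j=d_{j+1}s_{j+1}\quad(j<n),\\
d_is_j=s_{j-1}d_i\quad(i<j),\qquad d_is_j=s_jd_{i-1}\quad(i>j+1).
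\end{gather*}
Hence $ds+sd=F-{\rm id}$ on these tensors. Since $\tilde\varphi d=0$, this gives (i). We have $d_iF=Fd_i$ on any tensor in which, of two adjacent factors, at least one belongs to $B$. This gives (ii).
\end{proof}

The next lemma is a form of a well-known lemma of Glimm.

\begin{lem}\label{Glimm}
Let $B$ be a hereditary subalgebra and let $k\ge1$. There exist elements $a_1,\dots,a_k\in B$, a positive contraction $e\in B$ and a hereditary subalgebra $B_0\subset B$ such that $a_ia_j^*=\delta_{ij}e$ and $e$ acts as a unit on $B_0$.
\end{lem}

\begin{proof}
The algebra $B$ acts irreducibly on $P_BH$. This space is infinite dimensional, because $A$ contains no non-zero compact operator. By Kadison's transitivity theorem, $M_k$ is a quotient of a C*-subalgebra of $B$. Since the cone $C_0(0,1]\otimes M_k$ is projective \cite{lor}, there is a non-zero $*$-homomorphism $\pi$ from this cone to $B$. Choose $g\ge0$ with compact support in $(0,1]$ such that $\pi(g\otimes e_{11})\ne0$, and $f\in C_0(0,1]$ with $0\le f\le1$ and $fg=g$. Take $a_i=\pi(f\otimes e_{1i})$ and $e=\pi(f^2\otimes e_{11})$, and let $B_0$ be the hereditary subalgebra generated by $\pi(g\otimes e_{11})$.
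\end{proof}

The amplification $\Phi_k$ of an $n$-cochain $\Phi$ is defined, for $X_1,\dots,X_n\in M_k(A)$, by
$$\Phi_k(X_1,\dots,X_n)[l_0,l_n]=\sum_{l_1,\dots,l_{n-1}}\Phi(X_1[l_0,l_1],\dots,X_n[l_{n-1},l_n]).$$
Averaging over matrix algebras in order to control amplifications is a device from \cite{ces}. We use the following local version.

\begin{prop}\label{amplification}
With the notation of Lemma \ref{Glimm}, let $v_i=k^{-1/2}ea_i$. For $\varphi\in C^n(A,Y)$, define
$$\Phi=v\cdot\varphi,\qquad\theta(x_1,\dots,x_{n-1})=e\,(h_v\varphi)(ex_1e,\dots,ex_{n-1}e).$$
Then $\|\Phi\|\le\|\Phi_k\|\le\|\varphi\|$, $|\Phi|\le|\varphi|_B$, $\|\theta\|\le n\|\varphi\|$ and $|\theta|\le n|\varphi|_B$.
\end{prop}

\begin{proof}
For each choice of signs, $c=\sum\pm v_i$ satisfies $cc^*=e^3$, so it is a contraction in $B$. The tensor $\sum v_i\otimes v_i^*$ is the average of the tensors $c\otimes c^*$. Therefore, on contractions, $\Phi$ and each of the $n$ terms of $\theta$ is an average of expressions $b\varphi(y_1,\dots,y_n)b'$ with $b,b',y_1,\dots,y_n$ in the unit ball of $B$. This proves the last three estimates.

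Let $a$ be the column with entries $a_1,\dots,a_k$. It is a contraction because $aa^*=e\otimes1$. Let $w_{li}=k^{-1/2}a_l^*a_i$. For $X\in M_k(A)$, we have
$$w_{li}^*(a^*Xa)w_{mj}=v_i^*X[l,m]v_j,\qquad a_lw_{mi}=\delta_{lm}v_i.$$
Consequently
$$\Phi_k(X_1,\dots,X_n)=a\,(w\cdot\varphi)(a^*X_1a,\dots,a^*X_na)\,a^*.$$
By the orthogonality relations, $\sum w_{li}\otimes w_{li}^*=\int_{U(k)}a^*ga\otimes(a^*ga)^*\,dg$. Each $a^*ga$ is a contraction, so $\|w\cdot\varphi\|\le\|\varphi\|$. Hence $\|\Phi_k\|\le\|\varphi\|$.
\end{proof}

The next lemma replaces the fact that a continuous function which is large at a point is large on an open set. It is here that we use the $A$-valued scalar product of $E$.

\begin{lem}\label{open}
Let $f\in E$, let $B$ be a hereditary subalgebra and suppose that $\|fP_B\|>\lambda>0$. Then there is a hereditary subalgebra $B'\subset B$ such that $\|f\xi\|\ge\lambda\|\xi\|$ for all $\xi\in P_{B'}H$.
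\end{lem}

\begin{proof}
There are $b\in B$ and $\zeta\in H$ with $\|fb\zeta\|>\lambda\|b\zeta\|$. Hence the element $c=b^*(f^*f-\lambda^2)b$ of $B$ has a non-zero positive part $c_+$. For $y=bc_+$, we have $y^*(f^*f-\lambda^2)y=c_+^3$. Thus $y\ne0$, and the required inequality holds on $\overline{yH}$. Let $B'$ be the hereditary subalgebra generated by $yy^*$.
\end{proof}

We now average in the last variable, as Christensen and Sinclair do for completely bounded maps on von Neumann algebras \cite{cs:module}. Given $\Phi\in C^n(A,Y)$ and a finitely supported probability measure $\mu$ on the unitary group of $A$, we set
$$\psi_\mu(t)=\int\Phi(t,g)g^*\,d\mu(g),\qquad t\in A^{n-1}.$$
We denote by $u\mu$ the left translate of $\mu$ by a unitary $u$. We are going to find a measure which is almost invariant on a small hereditary subalgebra. The underlying fact is that a ball in a Hilbert space contains no arbitrarily deep separated dyadic tree in the sense of James \cite{james}. Since the depth is bounded in advance, a single amplification of $\Phi$ is enough.

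\begin{prop}\label{tree}
Let $\Phi\in C^n(A,Y)$, $\eta>|\Phi|$ and $k=2^N$. Assume that $N\eta^2>4\|\Phi_k\|^2$. Then, for every hereditary subalgebra $B_0$, there exist a hereditary subalgebra $B'\subset B_0$ and a finitely supported probability measure $\mu$ on $G(B_0)$ such that
$$\|(\psi_{u\mu}(t)-\psi_\mu(t))P_{B'}\|\le5\eta$$
for all $u\in G(B')$ and all $(n-1)$-tuples $t$ of contractions in $A$.
\end{prop}

\begin{proof}
Suppose not. We construct hereditary subalgebras $B_0\supset B_1\supset\dots\supset B_N$ and measures $\mu_0,\dots,\mu_N$, where $\mu_0$ is the point mass at $1$. Given $B_{l-1}$ and $\mu_{l-1}$, there are $u_l\in G(B_{l-1})$ and a tuple of contractions $t_l$ such that
$$z_l=\psi_{u_l\mu_{l-1}}(t_l)-\psi_{\mu_{l-1}}(t_l)$$
satisfies $\|z_lP_{B_{l-1}}\|>5\eta$. Since $|\Phi|<\eta$, there is $f\in E$ with $\|z_l-f\|\le2\eta$. Lemma \ref{open}, applied to $f$ and $\lambda=3\eta$, gives $B_l\subset B_{l-1}$ such that
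\begin{equation}\label{large}
\|z_l\xi\|\ge\eta\|\xi\|\qquad\text{for all }\xi\in P_{B_l}H.
\end{equation}
We set $\mu_l=\frac12(\mu_{l-1}+u_l\mu_{l-1})$. This is the law of $u_l^{\sigma_l}\cdots u_1^{\sigma_1}$ when the $\sigma_j$ are independent and uniform in $\{0,1\}$.

Fix a unit vector $\xi\in P_{B_N}H$. For $\sigma\in\{0,1\}^N$, let $g_\sigma=u_N^{\sigma_N}\cdots u_1^{\sigma_1}$. For $1\le l\le N$, a \emph{node of level $l$} is a sequence $\tau=(\tau_{l+1},\dots,\tau_N)$ of $0$'s and $1$'s. There are $2^{N-l}$ nodes of level $l$ and $k-1$ nodes in all. For a node of level $l$, the unitary $g_\tau=u_N^{\tau_N}\cdots u_{l+1}^{\tau_{l+1}}$ belongs to $G(B_l)$, so $g_\tau^*\xi$ is a unit vector of $P_{B_l}H$. Define
$$O[\tau,\sigma]=\begin{cases}2^{-l/2}(2\sigma_l-1)&\text{if $\sigma$ extends $\tau$,}\\0&\text{otherwise.}\end{cases}$$
The rows of $O$ are the Haar functions, which are orthonormal. Hence the matrix $X_n[\tau,\sigma]=O[\tau,\sigma]g_\tau^*g_\sigma$ is a contraction. For $j<n$, let $X_j$ be the diagonal matrix indexed by the nodes whose entry at a node of level $l$ is the $j$-th component of $t_l$. We complete these matrices by zeros to elements of $M_k(A)$.

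Apply $\Phi_k(X_1,\dots,X_n)$ to the unit vector $(2^{-N/2}g_\sigma^*\xi)_\sigma$. The component of the result at a node $\tau$ of level $l$ is
$$2^{-N/2}\sum_\sigma O[\tau,\sigma]\,\Phi(t_l,g_\tau^*g_\sigma)(g_\tau^*g_\sigma)^*g_\tau^*\xi=\tfrac12\,2^{(l-N)/2}\,z_lg_\tau^*\xi.$$
By \eqref{large}, each level contributes at least $\eta^2/4$ to the square of the norm. Therefore $N\eta^2/4\le\|\Phi_k\|^2$, which is a contradiction.
\end{proof}

We can now produce the local primitive.

\begin{thm}\label{local}
Let $\varphi\in C^n(A,Y)$ be a cocycle, where $n\ge1$. Let $B$ be a hereditary subalgebra and let $\eta>|\varphi|_B$. Then there exist a hereditary subalgebra $B'\subset B$ and $\chi\in C^{n-1}(A,Y)$ such that
$$\|\chi\|\le(n+1)\|\varphi\|,\qquad|\chi|\le(n+1)|\varphi|_B,\qquad\|\varphi-\partial\chi\|_{B'}\le5\eta.$$
In particular, if $\varphi$ takes its values in $E$, so does $\chi$, and $\eta>0$ is arbitrary.
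\end{thm}

\begin{proof}
Choose $N$ with $N\eta^2>4\|\varphi\|^2$ and let $k=2^N$. Take $B_0$, $\Phi$ and $\theta$ from Lemma \ref{Glimm} and Proposition \ref{amplification}, and then $B'$ and $\mu$ from Proposition \ref{tree}. The cochain $\chi=(-1)^n\psi_\mu-\theta$ satisfies the first two estimates.

Since $\sum v_iv_i^*=e^3$ and $e$ act as units on $B_0$, Lemma \ref{homotopy}(i) gives $\|\varphi+\partial\theta-\Phi\|_{B_0}=0$. It remains to estimate $\Phi-(-1)^n\partial\psi_\mu$ on $B'$. Let $b,b',x_1,\dots,x_n$ be contractions in $B'$ and let $t=(x_1,\dots,x_{n-1})$. For $g\in G(B_0)$, the element $g^*b'$ belongs to $B_0$, so $b\,\partial\Phi(x_1,\dots,x_n,g)g^*b'=0$ by Lemma \ref{homotopy}(ii). We expand this identity and integrate it with respect to $\mu$. We obtain
$$b\,\big(\Phi-(-1)^n\partial\psi_\mu\big)(x_1,\dots,x_n)\,b'=bR(x_n)b',$$
where
$$R(y)=\int\Phi(t,yg)g^*\,d\mu(g)-\psi_\mu(t)y.$$
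For $u\in G(B')$, we have $R(u)=(\psi_{u\mu}(t)-\psi_\mu(t))u$, and $u$ commutes with $P_{B'}$. Hence $\|R(u)P_{B'}\|\le5\eta$. Since $R$ is linear and bounded, the Russo--Dye theorem extends this bound to the unit ball of $B'+\C1$, and in particular to $x_n$.
\end{proof}

\section{From local primitives to global ones.}

Suppose that there is a constant $C$ such that every cocycle $\varphi\in C^n(A,E)$ admits $\chi\in C^{n-1}(A,E)$ with
\begin{equation}\label{half}
\|\chi\|\le C\|\varphi\|,\qquad\|\varphi-\partial\chi\|\le\tfrac12\|\varphi\|.
\end{equation}
Then, by iterating and summing a geometric series, we obtain a primitive of norm at most $2C\|\varphi\|$.

Simplicity enters in the following form: for every non-zero positive $b_0\in A$, there are finitely many $c_j\in A$ with $\sum c_jb_0^2c_j^*=1$. In particular, for every hereditary subalgebra $B$, there is a finite family $v$ in $AB$ such that $\sum v_iv_i^*=1$. We call it a \emph{partition of unity subordinate to $B$}. By Lemma \ref{homotopy}, applied to the hereditary subalgebra $A$, every cocycle $\varphi$ satisfies
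\begin{equation}\label{spread}
\varphi+\partial h_v\varphi=v\cdot\varphi.
\end{equation}
The right-hand side involves only the restriction of $\varphi$ to $B$. The problem is to bound it independently of the number of elements of $v$.

In the absence of traces, this can be done with the Grothendieck inequality, in the spirit of \cite{cs:dual}. We use two results of Haagerup.
\begin{itemize}
\item If $F$ is a bounded bilinear form on $A$, there are states $f_1,f_2,f_3,f_4$ such that, for all $x,y\in A$,
$$|F(x,y)|\le\|F\|\big(f_1(x^*x)+f_2(xx^*)\big)^{1/2}\big(f_3(y^*y)+f_4(yy^*)\big)^{1/2}.$$
This is the main theorem of \cite{haa:groth}.
\item If $A$ has no tracial state, there is a finite family $(a_i)$ in $A$ with $\sum a_i^*a_i=1$ and $\|\sum a_ia_i^*\|<1$. This is \cite[Lemma 2.1]{haa:quasi}.
\end{itemize}

\begin{prop}\label{traceless}
Assume that $A$ has no tracial state and let $B$ be a hereditary subalgebra. There is a partition of unity $v$ subordinate to $B$ such that, for all $\varphi\in C^n(A,E)$,
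$$\|v\cdot\varphi\|\le2^{n+1}\|\varphi\|_B,\qquad\|h_v\varphi\|\le2^{n+1}\|\varphi\|.$$
\end{prop}

\begin{proof}
Choose positive contractions $b_0\ne0$ and $b$ in $B$ with $b_0b=b_0$, and write $1=\sum c_jb_0^2c_j^*$. Replacing Haagerup's family $(a_i)$ by the family of its products of a given length, we can make $\|\sum a_ia_i^*\|$ arbitrarily small. The family $v=(a_i^*c_jb_0)$, which we reindex by a single letter, then satisfies
$$\sum v_iv_i^*=1,\qquad\sum v_i^*v_i\le1,\qquad v_ib=v_i.$$
The Grothendieck and Cauchy--Schwarz inequalities give
$$\Big|\sum F(xv_i,v_i^*y)\Big|\le2\|F\|\|x\|\|y\|.$$
Thus, inserting $\sum v_i\otimes v_i^*$ between two adjacent variables of a bounded multilinear form at most doubles its norm.

Let $\omega$ be a linear functional of norm one on $E$. The form
$$(x_0,\dots,x_{n+1})\mapsto\omega\big(x_0b\,\varphi(bx_1b,\dots,bx_nb)\,bx_{n+1}\big)$$
has norm at most $\|\varphi\|_B$. If we make the $n+1$ possible insertions and set $x_0=x_{n+1}=1$, we get $\omega\circ(v\cdot\varphi)$. This proves the first estimate. The $j$-th term of $\omega\circ h_v\varphi$ is obtained from the form $\omega(\varphi(y_1,\dots,y_n)y_{n+1})$ by making the last $n-j$ insertions and setting $y_{j+1}=y_{n+1}=1$. This proves the second.
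\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\varphi\in C^n(A,E)$ be a non-zero cocycle. Theorem \ref{local} gives $B$ and $\chi_0\in C^{n-1}(A,E)$ such that $\|\chi_0\|\le(n+1)\|\varphi\|$ and such that $\varphi'=\varphi-\partial\chi_0$ satisfies $\|\varphi'\|_B\le2^{-n-2}\|\varphi\|$. Note that $\|\varphi'\|\le(1+(n+1)^2)\|\varphi\|$. Take $v$ as in Proposition \ref{traceless} and let $\chi=\chi_0-h_v\varphi'$. By \eqref{spread}, $\varphi-\partial\chi=v\cdot\varphi'$. Hence \eqref{half} holds with a constant depending only on $n$.
\end{proof}

When $A$ has a trace, the condition $\sum v_i^*v_i\le1$ cannot be met for small $B$. We shall instead reduce the problem to derivations, for which we have the following estimate.

\begin{thm}[\cite{oai:sim}]\label{similarity}
There is a universal constant $\kappa\ge1$ such that, for every C*-algebra $D$, every non-degenerate representation of $D$ on a Hilbert space $L$ and every bounded derivation $\delta:D\ra\B(L)$, one has $\|\delta\|_{cb}\le\kappa\|\delta\|$.
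\end{thm}

Indeed, the similarity theorem \cite[Theorem 1.1]{oai:sim} implies that $\delta$ is inner. For inner derivations, the inequality follows from the uniform commutator estimate \cite[Theorem 1.2]{oai:sim} and Kaplansky's density theorem. We only need the case where $D$ is a hereditary subalgebra of $A$. If $A$ is nuclear, so is $D$, and the estimate has long been known (see \cite{pis}).

\begin{cor}\label{derivation}
Let $v$ be a partition of unity subordinate to $B$. Let $A$ be represented unitally on $L$ and let $\delta:A\ra\B(L)$ be a bounded derivation. Then $h_v\delta=\sum\delta(v_i)v_i^*$ satisfies
$$\|h_v\delta\|\le\kappa\|\delta\|,\qquad\|\delta+\partial h_v\delta\|\le\kappa\|\delta\|_B.$$
\end{cor}

\begin{proof}
The row $(v_i)$ has norm one, which gives the first estimate. The map $\delta_B(y)=P_B\delta(y)P_B$ is a derivation of $B$ on $P_BL$, of norm $\|\delta\|_B$. Since $v_iP_B=v_i$, we have $(v\cdot\delta)(x)=\sum v_i\delta_B(v_i^*xv_j)v_j^*$. The matrix $(v_i^*xv_j)$ has its entries in $B$ and has norm at most $\|x\|$. We conclude by \eqref{spread}.
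\end{proof}

We regard $Y$ as an off-diagonal corner of $\B(H\oplus H')$, so that the corollary applies to derivations with values in $E$.

\begin{proof}[Proof of Theorem \ref{main}(i) in degree one]
Let $\delta:A\ra E$ be a non-zero bounded derivation. Theorem \ref{local} gives $B$ and $\chi_0\in E$ such that $\|\chi_0\|\le2\|\delta\|$ and such that $\delta'=\delta-\partial\chi_0$ satisfies $\|\delta'\|_B\le\|\delta\|/(2\kappa)$. By Corollary \ref{derivation}, $\chi=\chi_0-h_v\delta'$ satisfies \eqref{half} with $C=2+5\kappa$.
\end{proof}

In degree two, we first find a primitive with values in $Y$ and then correct it. The acyclicity of $Y$ is classical and goes back to \cite{kr}. We need it in a local form.

\begin{lem}\label{acyclic}
For every unit vector $\Omega\in H$, there are linear contractions $h_\Omega:C^n(A,Y)\ra C^{n-1}(A,Y)$ such that $\partial h_\Omega+h_\Omega\partial={\rm id}$ on $C^n(A,Y)$ for all $n\ge1$. If $\Omega\in P_BH$, then $\|h_\Omega\varphi\|_B\le\|\varphi\|_B$.
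\end{lem}

\begin{proof}
Since the representation is irreducible, $\B(H)$ is a direct summand of $A^{**}$. For $\xi\in H$, let $r_\xi\in\B(H)\subset A^{**}$ be the operator $\zeta\mapsto(\Omega|\zeta)\xi$. Then $\|r_\xi\|=\|\xi\|$, $r_\xi\Omega=\xi$ and $xr_\xi=r_{x\xi}$ for $x\in A$. For $t\in A^{n-1}$, the map $y\mapsto\varphi(t,y)\Omega$ extends to a weak*-to-weak continuous map from $A^{**}$ to $H'$, with the same norm. We set
$$(h_\Omega\varphi)(t)\xi=(-1)^n\varphi(t,r_\xi)\Omega.$$
The formula for $\partial\varphi(x_1,\dots,x_n,y)\Omega$ remains valid for $y\in A^{**}$. For $y=r_\xi$, it reads $h_\Omega\partial\varphi=\varphi-\partial h_\Omega\varphi$. If $\Omega$ and $\xi$ belong to $P_BH$, then $r_\xi$ belongs to $B^{**}$, so it is a weak* limit of elements of $B$ of norm at most $\|\xi\|$. This gives the last assertion.
\end{proof}

In the next statement, it is important that the estimates do not involve $\|\psi\|$.

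\begin{prop}\label{key}
Let $\psi\in C^1(A,Y)$ satisfy $|\psi|<\gamma$ and $|\partial\psi|<\eta\le\gamma$. Then there exist a hereditary subalgebra $B$ and $t\in Y$ such that
$$\|t\|\le63\gamma,\qquad|\psi-\partial t|_B\le8\eta.$$
\end{prop}

\begin{proof}
Theorem \ref{local}, applied to $\partial\psi$, gives $B_1$ and $\chi\in C^1(A,Y)$ with $|\chi|\le3\eta$ and $\|\partial(\psi-\chi)\|_{B_1}\le5\eta$. Choose a unit vector $\Omega\in P_{B_1}H$ and let $t_0=h_\Omega(\psi-\chi)$. By Lemma \ref{acyclic}, $\|\psi-\chi-\partial t_0\|_{B_1}\le5\eta$. Hence
$$|\psi-\partial t_0|_{B_1}\le8\eta,\qquad|\partial t_0|_{B_1}<9\gamma.$$

It remains to replace $t_0$ by an operator of small norm. Theorem \ref{local}, applied to $\partial t_0$ and $B_1$, gives $B\subset B_1$ and $\chi_0\in Y$ with $|\chi_0|<18\gamma$ and $\|\partial(t_0-\chi_0)\|_B\le45\gamma$. Choose $f\in E$ with $\|\chi_0-f\|\le18\gamma$ and a unit vector $\Omega'\in P_BH$. The operator $t_1=h_{\Omega'}\partial(t_0-\chi_0)$ satisfies $\partial t_1=\partial(t_0-\chi_0)$ and $\|P_Bt_1P_B\|\le45\gamma$. Let
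$$t=P_Bt_1P_B+\chi_0-f.$$
Then $\|t\|\le63\gamma$. For $b,b',x\in B$, we have $b\,\partial(t_0-t)(x)\,b'=b\,\partial f(x)\,b'\in E$. Therefore $|\psi-\partial t|_B=|\psi-\partial t_0|_B\le8\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) in degree two]
Consider the triples $(\pi,Q,Q')$, where $\pi$ is a unital representation of $\B(H\oplus H')$ and $Q,Q'$ are projections commuting with $\pi(A)$ such that $Q'\pi(E)Q=0$. For $y\in Y$, we have
\begin{equation}\label{distance}
\dist(y,E)=\sup\|Q'\pi(y)Q\|.
\end{equation}
The inequality $\ge$ is clear. Conversely, a functional of norm one which vanishes on $E$ can be written $(\xi'|\pi(\cdot)\xi)$ with unit vectors $\xi,\xi'$. The projections onto $\overline{\pi(A)\xi}$ and $\overline{\pi(A)\xi'}$ give a triple, and we conclude by the Hahn--Banach theorem.

Let $\psi\in C^1(A,Y)$ satisfy $|\partial\psi|=0$ and $|\psi|<\gamma$. We claim that there is $t'\in Y$ with
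\begin{equation}\label{claim}
\|t'\|\le200\kappa\gamma,\qquad|\psi-\partial t'|<\gamma/2.
\end{equation}
Apply Proposition \ref{key} with $\eta=\gamma/(20\kappa)$ and let $\psi'=\psi-\partial t$. Then $|\psi'|<127\gamma$ and $|\psi'|_B\le8\eta$. For each triple, $\delta(x)=Q'\pi(\psi'(x))Q$ is a derivation, because $\partial\psi'$ takes its values in $E$. By \eqref{distance}, $\|\delta\|\le|\psi'|$ and $\|\delta\|_B\le8\eta$. Let $v$ be a partition of unity subordinate to $B$ and let $s=h_v\psi'\in Y$, so that $Q'\pi(s)Q=h_v\delta$. Corollary \ref{derivation} and \eqref{distance} give
$$\dist(s,E)<127\kappa\gamma,\qquad|\psi'+\partial s|\le8\kappa\eta<\gamma/2.$$
Choose $f\in E$ with $\|s-f\|\le127\kappa\gamma$. Then $t'=t-s+f$ satisfies \eqref{claim}.

Now let $\varphi\in C^2(A,E)$ be a non-zero cocycle. Then $\psi=h_\Omega\varphi$ satisfies $\partial\psi=\varphi$ and $\|\psi\|\le\|\varphi\|$. We apply the claim repeatedly, starting with $\gamma=2\|\varphi\|$, and we sum the corrections. We obtain $t_\infty\in Y$ with $\|t_\infty\|\le800\kappa\|\varphi\|$ and $|\psi-\partial t_\infty|=0$. The cochain $\psi-\partial t_\infty$ is a primitive of $\varphi$ with values in $E$.
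\end{proof}

\section{Perturbations of the multiplication.}

In this section $E=A$ and $Y=\B(H)$, and $\iota:A\ra\B(H)$ is the inclusion. As in the linear problem, we first find a solution with values in $\B(H)$. We use Johnson's iteration for approximately multiplicative maps \cite{joh:amnm}. Note that Lemma \ref{acyclic} also holds when $A$ is finite dimensional.

\begin{lem}\label{representation}
Let $m$ be as in Theorem \ref{stability}, with $\epsilon\le1/24$. There is a linear map $\rho:A\ra\B(H)$ such that $\|\rho-\iota\|\le2\epsilon$ and $\rho(m(x,y))=\rho(x)\rho(y)$ for all $x,y\in A$.
\end{lem}

\begin{proof}
Let $\rho$ be any linear map with $\|\rho-\iota\|\le2\epsilon$ whose defect $\Delta(x,y)=\rho(x)\rho(y)-\rho(m(x,y))$ has norm at most $\epsilon$. The associativity of $m$ gives
$$\rho(x)\Delta(y,z)-\Delta(m(x,y),z)+\Delta(x,m(y,z))-\Delta(x,y)\rho(z)=0,$$
so $\|\partial\Delta\|\le6\epsilon\|\Delta\|$. The defect of $\rho-h_\Omega\Delta$ differs from $\Delta-\partial h_\Omega\Delta=h_\Omega\partial\Delta$ by at most $5\epsilon\|\Delta\|+\|\Delta\|^2$. Its norm is therefore at most $12\epsilon\|\Delta\|\le\|\Delta\|/2$. We iterate this correction, starting from $\iota$. The $j$-th correction ($j\ge0$) has norm at most $2^{-j}\epsilon$, so the hypotheses persist and the limit has the required properties.
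\end{proof}

The range of $\rho$ is an algebra close to $A$, and we want to conjugate it onto $A$. The passage from close algebras to derivations by means of almost invariant projections comes from Christensen's work on near inclusions \cite{chr:near}.

\begin{prop}\label{improvement}
There are universal constants $\epsilon_1,C_1>0$ with the following property. Let $A$ be infinite dimensional and let $\rho:A\ra\B(H)$ be a linear map whose range is an algebra. Suppose that $\|\rho-\iota\|\le\epsilon\le\epsilon_1$ and $|\rho-\iota|<\gamma\le\epsilon$. Then there is an invertible $S\in\B(H)$ such that $\rho'=S\rho(\cdot)S^{-1}$ satisfies
$$\|\rho'-\rho\|\le C_1\gamma,\qquad|\rho'-\iota|<\gamma/2.$$
\end{prop}

\begin{proof}
The constants implied by the notation $O(\cdot)$ are universal, and $\epsilon_1$ is small enough in terms of them. Let $\psi=\rho-\iota$ and $D=\rho(A)$. The algebra $D$ is closed. It contains $1$, which is the limit of $1-(1-\rho(1))^j$.

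\emph{Comparison of $A$ and $D$.} For $y\in D$, we have $\dist(y,A)\le2\gamma\|y\|$. For a contraction $x\in A$, we can write
\begin{equation}\label{split}
\psi(x)=a+r,\qquad a\in A,\quad\|a\|\le2\epsilon,\quad\|r\|\le\gamma.
\end{equation}
Since $x=\rho(x)-a-r$, the supremum $\lambda$ of $\dist(x,D)$ over the unit ball of $A$ satisfies $\lambda\le2\epsilon\lambda+\gamma$. Hence $\lambda\le2\gamma$. It follows that
\begin{equation}\label{compare}
|\dist(y,A)-\dist(y,D)|=O(\gamma\|y\|),\qquad y\in\B(H).
\end{equation}
We also note that, if $\|t\|=O(\gamma)$, then, for the norm of linear maps,
\begin{equation}\label{conjugate}
(1+t)\rho(\cdot)(1+t)^{-1}=\rho-\partial t+O(\epsilon\gamma).
\end{equation}

\emph{The local correction.} For contractions $x,y\in A$, the element
$$\rho(x)\rho(y)-\rho(xy)=\partial\psi(x,y)+\psi(x)\psi(y)$$
belongs to $D$ and has norm $O(\epsilon)$, so it is at distance $O(\epsilon\gamma)$ from $A$. By \eqref{split}, so is $\psi(x)\psi(y)$. Hence $|\partial\psi|=O(\epsilon\gamma)$. Proposition \ref{key} gives $B$ and $t$ with $\|t\|=O(\gamma)$ and $|\psi-\partial t|_B=O(\epsilon\gamma)$. We conjugate $\rho$ by $1+t$ and keep the notation $\rho,\psi,D$ for the new objects. By \eqref{conjugate}, we now have
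$$\|\psi\|=O(\epsilon),\qquad|\psi|=O(\gamma),\qquad|\psi|_B=O(\epsilon\gamma).$$
In particular, \eqref{compare} and \eqref{conjugate} still hold.

\emph{The global correction.} Consider the pairs $(\pi,Q)$, where $\pi$ is a unital representation of $\B(H)$ and $Q$ is the projection onto a closed subspace invariant under $\pi(D)$. We omit $\pi$ from the notation and write $y^Q=(1-Q)yQ$. For a row $(y_1,\dots,y_p)$ with entries in $\B(H)$, we have
\begin{equation}\label{rows}
\dist\big((y_1,\dots,y_p),M_{1,p}(D)\big)=\sup\|(y_1^Q,\dots,y_p^Q)\|.
\end{equation}
This is proved like \eqref{distance}. A functional of norm one on rows has the form $\sum(\xi'|\pi(y_i)\xi_i)$ with $\|\xi'\|\le1$ and $\sum\|\xi_i\|^2\le1$. If it vanishes on $M_{1,p}(D)$, the closed span of the spaces $\pi(D)\xi_i$ is invariant, contains the $\xi_i$ and is orthogonal to $\xi'$.

Fix a pair and let $\delta(x)=Qx-xQ$ for $x\in A$. Since $x^Q=-\psi(x)^Q$, we have
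$$\delta(x)=((x^*)^Q)^*-x^Q=\psi(x)^Q-(\psi(x^*)^Q)^*.$$
The first expression, together with \eqref{compare} and \eqref{rows}, gives $\|\delta\|=O(\gamma)$. Thus $Q$ commutes with the contractions of $A$ up to $O(\gamma)$. For contractions $b,b',x\in B$, we deduce that
$$\|b\,\psi(x)^Qb'\|\le\dist(b\psi(x)b',D)+O(\epsilon\gamma)=O(\epsilon\gamma),$$
where we have used \eqref{compare} and the bound on $|\psi|_B$. The second expression for $\delta$ now gives $\|\delta\|_B=O(\epsilon\gamma)$.

Let $v$ be a partition of unity subordinate to $B$, chosen independently of the pair. By Corollary \ref{derivation}, $w=\sum\delta(v_i)v_i^*$ satisfies
\begin{equation}\label{almost}
\|w\|=O(\gamma),\qquad\|\delta+\partial w\|=O(\epsilon\gamma).
\end{equation}
By Theorem \ref{similarity}, the row $(\delta(v_i))$ and the column $(\delta(v_i^*))$ have norm $O(\gamma)$. So has the row $(v_i^Q)$, because $v_i^Q=-(1-Q)\delta(v_i)$. As this holds for all pairs, \eqref{rows} provides $y_i\in D$ such that the row $(y_i-v_i)$ has norm $O(\gamma)$. The operator
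$$s=\sum(y_i-v_i)v_i^*\in\B(H)$$
has norm $O(\gamma)$ and does not depend on the pair. Moving $Q$ past the column $(v_i^*)$ and using $y_i^Q=0$, we see that both $s^Q$ and $w^Q$ are equal to $-\sum v_i^Qv_i^*$ up to $O(\gamma^2)$. Therefore, for a contraction $x\in A$,
$$\big(\psi(x)+\partial s(x)\big)^Q=\big(\delta(x)+\partial w(x)\big)^Q+O(\gamma^2)=O(\epsilon\gamma)$$
by \eqref{almost}. Since $\|\psi+\partial s\|=O(\epsilon)$, we deduce from \eqref{rows} and \eqref{compare} that $|\psi+\partial s|=O(\epsilon\gamma)$.

Finally we conjugate by $1-s$. By \eqref{conjugate}, the resulting map $\rho'$ satisfies $|\rho'-\iota|=O(\epsilon\gamma)$, which is less than $\gamma/2$ if $\epsilon_1$ is small enough. Each of the two conjugations has moved $\rho$ by $O(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
We may assume that $\epsilon>0$. Let $\rho_0$ be the map given by Lemma \ref{representation}. If $A$ is finite dimensional, then $A=\B(H)$ and we take $T=\rho_0$. Otherwise, let $C=3(1+2C_1)$, and choose $\epsilon_0\le1/24$ such that $C\epsilon_0\le\min(\epsilon_1,1/2)$. We apply Proposition \ref{improvement} repeatedly, with $C\epsilon$ in place of $\epsilon$ and with $\gamma_j=3\cdot2^{-j}\epsilon$. We obtain homomorphisms $\rho_j:(A,m)\ra\B(H)$ such that
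$$|\rho_j-\iota|<\gamma_j,\qquad\|\rho_{j+1}-\rho_j\|\le C_1\gamma_j,\qquad\|\rho_j-\iota\|\le C\epsilon.$$
Their limit $T$ is a homomorphism with values in $A$. It is a bijection of $A$ because $\|T-{\rm id}\|\le C\epsilon<1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Amir}]
Suppose not. Then there are simple unital C*-algebras $A_j$, C*-algebras $D_j$ which are $*$-isomorphic neither to $A_j$ nor to $A_j^{\rm op}$, and linear isomorphisms $T_j:D_j\ra A_j$ such that $\|T_j\|\le1$ and $\|T_j^{-1}\|\to1$. Along a free ultrafilter, they define a surjective isometry $T:{\bf D}\ra{\bf A}$ between the ultraproducts. The algebra ${\bf D}$ is unital, since its unit ball has an extreme point. By Kadison's theorem \cite{kad}, $T=uJ$, where $u$ is a unitary and $J$ is a Jordan isomorphism.

Kaplansky's density theorem, in an irreducible representation, gives $\sup_{\|x\|\le1}\|axb\|=\|a\|\|b\|$ in each $A_j$. Hence ${\bf A}$ is prime. By Herstein's theorem \cite{her}, a Jordan homomorphism onto a prime complex algebra is multiplicative or anti-multiplicative. Replacing the $D_j$ by their opposites if necessary, we may assume that $J$ is multiplicative.

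Represent $u$ by unitaries $u_j\in A_j$ and let $J_j=u_j^*T_j$. The distance between the multiplication $m_j(x,y)=J_j(J_j^{-1}(x)J_j^{-1}(y))$ and that of $A_j$ tends to $0$ along the ultrafilter. By Theorem \ref{stability}, $D_j$ and $A_j$ are isomorphic as Banach algebras for some $j$. By Gardner's theorem \cite{gar}, they are then $*$-isomorphic, which is a contradiction.
\end{proof}

\section{Concluding remarks}

We leave open the computation of $H^n(A,A)$ for $n\ge3$ when $A$ has a tracial state, even for the CAR algebra. The first step of our proof, Theorem \ref{local}, holds in that case. In the second step, degree two is special for two reasons. The class modulo $A$ of a primitive with values in $\B(H)$ is a derivation, so that Theorem \ref{similarity} applies to it. Moreover, the correction is a single element of $\B(H)/A$, which can always be lifted. In degree three, the correction would be a linear map from $A$ to $\B(H)/A$, and one would need a bounded linear lifting of it.

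The iteration in the proof of Theorem \ref{stability} also gives a spatial statement. If a linear map $\rho:A\ra\B(H)$ is sufficiently close to an irreducible representation of the simple unital algebra $A$, and if its range is an algebra, then this range is conjugate to $A$ by an operator close to $1$. The linearity of $\rho$ is used in an essential way in Proposition \ref{amplification}. Our arguments do not apply to algebras which are close only in the sense of Kadison and Kastler, that is, whose unit balls are close for the Hausdorff distance.

\end{document}
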